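\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\TSym}{TSym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Wh}{Wh}
\newcommand{\QQ}{\mathbf Q}\newcommand{\ZZ}{\mathbf Z}\newcommand{\FF}{\mathbf F}
\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}\newcommand{\Cp}{\mathbf C_p}
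\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}\newcommand{\HH}{\mathbf H}\newcommand{\sH}{\mathscr H}
\newcommand{\tA}{\widetilde{\mathbf A}}\newcommand{\tB}{\widetilde{\mathbf B}}
\newcommand{\tD}{\widetilde D}\newcommand{\BdR}{\mathbf B_{\mathrm{dR}}}
\newcommand{\DdR}{\mathbf D_{\mathrm{dR}}}\newcommand{\Dcris}{\mathbf D_{\mathrm{cris}}}
\newcommand{\rig}{\mathrm{rig}}\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\cBF}{{}_c\mathcal{BF}}\newcommand{\RI}{\mathcal{RI}}
\newcommand{\htimes}{\mathbin{\hat\otimes}}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Rankin--Eisenstein classes in universal deformation families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
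We show that the Rankin--Eisenstein classes of pairs of modular forms are specialisations of a single integral Euler system, defined over the product of two big Hecke algebras. The forms may have any slope, finite or infinite. The Beilinson--Flach classes of Coleman families are recovered from this system. We deduce one divisibility in Kato's main conjecture for the universal Rankin--Selberg family, and show that the main conjecture propagates along congruences.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p\ge5$ be a prime. This paper concerns the $p$-adic variation of the \emph{Rankin--Eisenstein classes} $\cBF^{[f,g,j]}$, from which the Euler system for the Rankin--Selberg convolution of two modular forms $f,g$ is built.

Kings, Loeffler and Zerbes \cite{KLZ} interpolated these classes in Hida families, and Loeffler and Zerbes \cite{LZ} did so in Coleman families. The classes of \cite{LZ} exist only in finite slope, depend on a choice of $p$-stabilisations, and have unbounded denominators. The Galois representations, on the other hand, vary integrally over the whole deformation space. The conjectures of Kato and Perrin-Riou predict an Euler system of rank two over that space, of which the Coleman-family classes are projections; see \cite{Kato93}, \cite[Conjecture 8.2.6]{LLZ} and \cite[\S2.3]{Loe}. For a single modular form, the universal Euler system was constructed by Nakamura \cite{Nak} and by Colmez and Wang \cite{CW}. For convolutions there are $p$-adic $L$-functions in which one form is ordinary and the other varies freely \cite{Loe,HL}, and partial results on bounded and rank two classes for fixed forms \cite{BLLV,BL}.

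Here we construct the universal Euler system for convolutions. For $i=1,2$, let $\bar\rho_i$ be an absolutely irreducible mod $p$ representation which is modular of tame level $N_i\ge5$. Let $R_i$ be the reduced big Hecke algebra at $\bar\rho_i$, and $\rho_i$ the Galois representation over it (\S\ref{s:curves}). Under mild hypotheses, and for suitable $N_i$, this is a universal deformation ring with no condition at $p$, of relative dimension 3 \cite{Boe}. Put
\[ R=R_1\htimes R_2,\qquad T=(\rho_1\htimes\rho_2)^*,\qquad N=\operatorname{lcm}(N_1,N_2), \]
and let $\bar T$ be the residual representation of $T$. We assume throughout that:
\begin{enumerate}
\item[(H1)] the groups $\bar\rho_1(G_{\Qp})$ and $\bar\rho_2(G_{\Qp})$ are non-abelian;
\item[(H2)] $H^0(\Qp,\bar T)=H^2(\Qp,\bar T)=0$.
\end{enumerate}
Hypothesis (H1) holds, for example, for all non-ordinary forms of weight at most $p$ and level prime to $p$. Hypothesis (H2) excludes at most eight of the twists of $\bar T$ by powers of the cyclotomic character.

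\begin{lettertheorem}
There is a unique class
\[ z\in H^1(\ZZ[1/Np],T)\otimes_RH^1(\Qp,T) \]
with the following property. Suppose $T$ specialises to $M(f\otimes g)^*(-j)$, where $f,g$ are eigenforms of weights $k+2,k'+2$ and levels $N_1p^r,N_2p^r$ for some $r\ge1$, and $0\le j\le\min(k,k')$. Then at this point
\[ (1\otimes\exp^*)(z)=\pm\frac{(k-j)!\,(k'-j)!}{k!\,k'!}\left(1-\frac{a_p(f)a_p(g)}{p^{1+j}}\right)\cBF^{[f,g,j]}\otimes(\omega_f\otimes\omega_g). \]
The localisation of $z$ lies in $\bigwedge^2H^1(\Qp,T)$, and $z$ is the bottom layer of a system of classes satisfying Euler system norm relations.
\end{lettertheorem}

Theorems \ref{t:main} and \ref{t:skew} give the normalisations. The eigenvalues $a_p(f)$ and $a_p(g)$ may vanish, so both forms may be supercuspidal at $p$. Since $z$ is integral, congruent pairs of forms have congruent classes, whatever their weights and slopes.

The Coleman-family classes depend on a triangulation, which singles out a linear functional on local cohomology. We construct the classes for all functionals at once. Siegel units give a Galois cohomology class for each vector in a tensor product of two completed cohomology groups which is invariant under the \emph{diagonal mirabolic subgroup} of $\GL_2(\Zp)$. By the Kirillov model of Colmez and Wang, each factor is described by a $(\varphi,\Gamma)$-module. The main observation is that invariance under the diagonal unipotent group produces the tensor product of these two $(\varphi,\Gamma)$-modules. The torus and the distribution relation for Siegel units then supply the two differentials $\gamma-1$ and $\varphi-1$ of the Herr complex.

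\begin{lettertheorem}[Theorem \ref{t:recip}]
Let $\cF,\cG$ be Coleman families of tame levels $N_1,N_2$ as in \cite{LZ}. On each component of weight space on which their twisted tensor product is a specialisation of $T$, the class $\cBF^{[\cF,\cG]}$ is obtained by applying a Perrin-Riou logarithm to the second factor of $z$. At the critical crystalline points specified in Theorem \ref{t:recip}, the image of $z$ under $\exp^*\otimes\exp^*$ is the algebraic part of $L(f,g,1+j)$, with the Euler factor at $p$ removed.
\end{lettertheorem}

Applying Kolyvagin's method across the deformation space gives our arithmetic result.

\begin{lettertheorem}[Theorem \ref{t:zeta} and Corollary \ref{c:imc}]
Assume the hypotheses on $\bar T$ listed in \S\ref{s:hyp}. Let $\cR$ be the normalisation of an irreducible component of $\Spec R$ through a pair of newforms of tame levels $N_1,N_2$. Then $z$ comes from a unique element of
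\[ \det{}^{-1}_{\cR}R\Gamma(\ZZ[1/Np],T\otimes\cR). \]
Consequently one divisibility in Kato's cyclotomic main conjecture holds at every point of $\cR$ whose cyclotomic class is non-zero. If equality holds at one such point, it holds at all of them.
\end{lettertheorem}

For a single modular form, propagation results of this kind are found in \cite{Nak,FW}.

\begin{remark*}
We do not prove the opposite divisibility. Also, while Theorem A applies at classical points of every type, the formula for critical $L$-values is proved only at crystalline points, where it rests on the reciprocity law of \cite{LZ}.
\end{remark*}

\section{Local preliminaries}

\subsection{Period rings: notation and conventions}\label{s:rings}

Let $E/\Qp$ be a finite extension, which we enlarge when necessary, with ring of integers $\cO$ and residue field $\FF$. We write $(-)^\vee$ for the Pontryagin dual. Let $\chi$ be the cyclotomic character of $G_{\Qp}$, $G_\infty$ its kernel, $\Gamma=G_{\Qp}/G_\infty$, and $\Gamma_1\cong\Zp$ the pro-$p$ quotient of $\Gamma$.

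Let $\tA\supset\tA^+\supset\tA^{++}$ be the Witt vectors of $\Cp^\flat$, of its valuation ring and of its maximal ideal. Inverting $p$ gives $\tB\supset\tB^+\supset\tB^{++}$. Fix a basis $\varepsilon=(\zeta_{p^r})_r$ of $\Zp(1)$, which we use to trivialise Tate twists, and put
\[ X=[\varepsilon]-1,\qquad \xi=X/\varphi^{-1}(X),\qquad t=\log(1+X). \]
Since $\xi$ acts invertibly on $\tB^+/\tB^{++}$, we have
\begin{equation}\label{e:polar}
\xi^{-r}\tB^{++}/\tB^{++}=\xi^{-r}\tB^+/\tB^+=t^{-r}\BdR^+/\BdR^+ .
\end{equation}
We call the image of an element in the last group its \emph{polar part}.

For a representation $V$ of $G_{\Qp}$, put $\tD(V)=(V\otimes\tA)^{G_\infty}$ and define $\tD^{++}(V)$ similarly. Let $D(V)\subset\tD(V)$ be Fontaine's $(\varphi,\Gamma)$-module, over the $p$-adic completion $\mathbf A$ of $\cO((X))$, and let $D^{++}=D\cap\tD^{++}$. Set
\[ \cK(V)=\tD(V)/\tD^{++}(V). \]
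Write $n(b)=\stbt1b01$ and $d(a)=\stbt a001$. These generate the mirabolic subgroup $P\subset\GL_2(\Qp)$, and we put $P_0=P\cap\GL_2(\Zp)$. The group $P$ acts on $\tD(V)$ and $\cK(V)$, with $n(b)=[\varepsilon^b]$, $d(p)=\varphi$ and $d(\chi(\sigma))=\sigma$. We use the following facts from \cite[Chapters II and IV]{Col}.
\begin{enumerate}[(a)]
\item If $V$ is finite, then $V\otimes\tA$ and $V\otimes\tA^{++}$ have no higher $G_\infty$-cohomology. Hence $\cK$ is exact, and $\cK(V)=(V\otimes\tA/\tA^{++})^{G_\infty}$.
\item If $V$ is finite, then $D^{++}$ is compact and open in $D$, and $\varphi^s(D^{++})$ shrinks to $0$ as $s\to\infty$. The union of the $\varphi^{-r}(D)$ is dense in $\tD$, and $\tD^{++}$ is open in $\tD$.
\item If $V$ is an absolutely irreducible $E$-linear representation of dimension 2, then the Banach space $\cK(V)$ is a topologically irreducible representation of $P$ \cite[\S IV.5]{Col}.
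\end{enumerate}
We extend $\cK$ to discrete torsion modules by direct limits.

\subsection{Galois cohomology}

The map $\varphi-1$ is bijective on $\tA^{++}$, and surjective on $\tA$ with kernel $\Zp$. So there is an exact sequence
\[ 0\to V\to V\otimes\tA/\tA^{++}\xrightarrow{\varphi-1}V\otimes\tA/\tA^{++}\to0, \]
with connecting map $\partial:\cK(V)^\Gamma/(\varphi-1)\to H^1(\Qp,V)$.

\begin{lemma}\label{l:herr}
If $V$ is finite and $H^2(\Qp,V)=0$, then $\partial$ is an isomorphism.
\end{lemma}

\begin{proof}
By (a), the long exact sequence reads
\[ 0\to\cK(V)^\Gamma/(\varphi-1)\to H^1(\Qp,V)\to\cK(V)_\Gamma\xrightarrow{\varphi-1}\cK(V)_\Gamma\to0. \]
It is therefore enough to show that $\cK(V)_\Gamma$ is finite. By (b), it is a direct limit of copies of $(D/D^{++})_\Gamma$. The Pontryagin dual of this group embeds in $D(V^\vee(1))^\Gamma$. The latter has order at most $\#V$, by d\'evissage and the equality $\FF_p((X))^\Gamma=\FF_p$.
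\end{proof}

\begin{lemma}\label{l:exp}
Let $V$ be de Rham, and suppose $y\in\xi^{-r}\tD^{++}(V)$ has Galois-invariant polar part $s\in\DdR(V)/\Fil^0$. Then $\partial(y)=\exp(s)$.
\end{lemma}

\begin{proof}
We use the rings $\tB^+_\rig$, $\tB^\dagger$ and $\tB^\dagger_\rig$ of \cite{Ber}. By the fundamental exact sequence there is a $\varphi$-invariant $b\in V\otimes t^{-r}\tB^+_\rig$ with polar part $s$, and $\exp(s)$ is the class of $\sigma\mapsto(\sigma-1)b$.

The elements $t/\varphi^i(\xi)$ for $i\ge0$ are bounded in $\tB^+_\rig$, and $\varphi^i(\xi^ry)\to0$. Hence
\[ c=b-\sum_{i\ge0}\varphi^i(y) \]
converges in $V\otimes t^{-r}\tB^+_\rig$, and $(\varphi-1)c=y$. For $i\ge0$, the polar part of $c$ along $\varphi^i(\xi)=0$ is that of $\varphi^i(b-y)$, which is zero. These divisors include all zeros of $t$ near the boundary, so $c\in V\otimes\tB^\dagger_\rig$. Now $\varphi-1$ is surjective on $\tB^\dagger$, and its kernel on $\tB^\dagger_\rig$ is $\Qp$. It follows that $c\in V\otimes\tB^\dagger$, so we may use $c$ to compute $\partial(y)$. Finally, $(\sigma-1)y\in V\otimes\tB^{++}$ by \eqref{e:polar}, and so $(\sigma-1)c\equiv(\sigma-1)b$ modulo $V\otimes\tB^{++}$.
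\end{proof}

\subsection{The convolution map}

Let $V_1,V_2,C$ be representations of $G_{\Qp}$ which are finite and free over $\cO/p^n$, with $C$ unramified. Put $D_C=(C\otimes W(\overline\FF_p))^{G_{\Qp}}$ and $V=V_1\otimes V_2\otimes C(-1)$. We define two maps on
\[ \mathcal D=\tD(V_1)\otimes_{\mathbf A}\tD(V_2)\otimes_\cO D_C. \]
The first is multiplication $\mu:\mathcal D\to\tD(V)$. The second is
\[ \Theta:\mathcal D\to\cK(V_1)\otimes_\cO\cK(V_2)\otimes_\cO D_C,\qquad
y_1\otimes y_2\otimes e\mapsto\sum_{a\in\ZZ}X^ay_1\otimes d(-1)\big((1+X)X^{-a-1}y_2\big)\otimes e. \]
The sum is finite, since $X^ay_i\in\tD^{++}$ for large $a$. Shifting the index shows that $\Theta$ is balanced for $X^{\pm1}$, and hence for $\mathbf A$ by continuity. Let $P$ act diagonally on the first two factors of the target, and put
\[ U=\sum_{b=0}^{p-1}n(b)d(p)\otimes\varphi. \]

\begin{lemma}\label{l:theta}
The image of $\Theta$ is fixed by $n(\Zp)$. Moreover $\Theta(\sigma y)=\chi(\sigma)\,\sigma\Theta(y)$ for $\sigma\in\Gamma$, and $\Theta(\varphi y)=U\Theta(y)$.
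\end{lemma}

\begin{proof}
The first claim says that $\Theta$ is balanced for $1+X$. The families $(X^a)$ and $((1+X)X^{-a-1})$ are dual topological bases of $\mathbf A/p^n$ for the pairing
\[ \{F,G\}=\operatorname{res}\left(FG\,\frac{dX}{1+X}\right), \]
and $\Theta$ may be computed using any pair of dual bases $(F_a),(G_a)$. We have $\{\sigma F,\sigma G\}=\chi(\sigma)^{-1}\{F,G\}$. Thus $(\sigma F_a)$ and $(\chi(\sigma)\sigma G_a)$ are again dual, which gives the second claim. The residue is invariant under the operator $\psi$. Thus $((1+X)^b\varphi F_a)$ and $((1+X)^{-b}\varphi G_a)$, with $0\le b<p$, are also dual bases, which gives the third.
\end{proof}

\begin{proposition}\label{p:J}
Suppose $H^2(\Qp,V)=0$. There is a functorial map
\[ J:H^1(\Qp,V)\to\big(\cK(V_1)\otimes\cK(V_2)\otimes D_C\big)^{P_0}/(U-1) \]
such that $J(\partial\mu(y))=\Theta(y)$ for every $y\in\mathcal D$ for which $\mu(y)\in\cK(V)$ and $\Theta(y)$ are both $\Gamma$-invariant.
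\end{proposition}

\begin{proof}
The map $\mu$ identifies $D(V_1)\otimes_{\mathbf A}D(V_2)\otimes D_C$ with $D(V)$, so we may regard $\Theta$ as a map on $D(V)$. It is then $\Gamma$-equivariant, because of the twist by $-1$. It kills the image of $D^{++}(V_1)\otimes D^{++}(V_2)\otimes D_C$, which is open. By (b), it therefore kills $\varphi^sD^{++}(V)$ for large $s$.

Thus $\Theta\varphi^s$ maps $(D/D^{++})^\Gamma$ to the target of $J$. By Lemma \ref{l:theta}, the resulting map is independent of $s$ and invariant under $\varphi$. It extends uniquely to a $\varphi$-invariant map on $\cK(V)^\Gamma=\bigcup_r\varphi^{-r}(D/D^{++})^\Gamma$. By Lemma \ref{l:herr} this defines $J$.

Given $y$, a small change in its tensor factors alters neither $\Theta(y)$ nor the class of $\mu(y)$. So we may assume that $\varphi^ry$ comes from $D(V)$. Then $J(\partial\mu(y))=\Theta(\varphi^{r+s}y)=U^{r+s}\Theta(y)$, which is congruent to $\Theta(y)$.
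\end{proof}

\section{Completed cohomology and $q$-expansions}

In this section we treat one factor at a time, and write $N,R,\rho$ for $N_i,R_i,\rho_i$. The results of \S\S\ref{s:qexp}--\ref{s:kir} are a form of the Kirillov model of Colmez and Wang \cite{CW}, who work under a weaker hypothesis than (H1). We include proofs, using Kummer theory, because we need the exact normalisations.

\subsection{Modular curves: notation and conventions}\label{s:curves}

We follow \cite[\S\S3.1, 3.4]{LZ} for the curves $Y(M,N)$, the Tate module sheaf $\sH$, and the representation $M(f)\subset H^1_c(Y_1(N_f)_{\overline\QQ},\Sym^k\sH^\vee)\otimes E$ attached to an eigenform $f$ of weight $k+2$.

Let $Y_\infty$ be the tower of curves $Y_r=Y(p^r,Np^r)$. It classifies elliptic curves $A$ with a point of order $N$ and a basis $e_1,e_2$ of $T_pA$. The group $\GL_2(\Qp)$ acts by quasi-isogenies. We normalise its action on cohomology so that $\stbt ab01$ is pullback along
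\begin{equation}\label{e:action}
(e_1,e_2)\mapsto(a^{-1}(e_1+be_2),e_2).
\end{equation}
The diamond operator $\langle u\rangle$ multiplies the whole level structure by $u$. The operator $T_\ell$, for $\ell\ne p$, is defined by transporting level structures along $\ell$-isogenies out of $A$. For $\ell\mid N$ it is $U_\ell$.

Let $\mathfrak m$ be a maximal ideal attached to $\bar\rho$ in the algebra generated by these operators. Put
\[ \HH=\varinjlim_rH^1(Y_{r,\overline\QQ},E/\cO)_{\mathfrak m}. \]
Since $\bar\rho$ is irreducible, the localised cohomology is concentrated in degree 1, and is unchanged if we use compact supports or compactified curves. By Hochschild--Serre, $\HH$ is $p$-divisible, injective as a smooth $\GL_2(\Zp)$-module, and divisible by $n(1)-1$. Its invariants under an open subgroup of $\GL_2(\Zp)$ are the cohomology at that level.

Let $\mathbf T$ be the completed Hecke algebra acting on $\HH$, and let $R$ be its reduced quotient. There is a representation $\rho:G_\QQ\to\GL_2(\mathbf T)$ on which geometric Frobenius has characteristic polynomial $Z^2-T_\ell Z+\ell\langle\ell\rangle$. The Eichler--Shimura relation and the irreducibility of $\bar\rho$ give
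\[ \HH=\rho\otimes_{\mathbf T}\Pi,\qquad \Pi=\Hom_{\mathbf T[G_\QQ]}(\rho,\HH); \]
see \cite[\S5]{Eme}. Let $\rho'$ be the twist of $\rho$ by the character $(\det\rho)^{-1}$, and define $M'(f)$ from $M(f)$ in the same way. A basis of $\bigwedge^2\rho$ identifies $\rho'$ with $\rho^*$.

\subsection{Classical points}\label{s:classical}

We write $e^{[a]}=e^a/a!$ in the algebra $\TSym^\bullet(\Zp e_1\oplus\Zp e_2)$. A class $x\in H^1_c(Y_{r,\overline\QQ},\Sym^k\sH^\vee)$ can be evaluated at $u\in\TSym^k$, giving a class $x(u)$ in the completed cohomology $\varprojlim_n\HH[p^n]$. For $g\in P$ we have $g\cdot x(u)=(g*x)(gu)$. Here $*$ is the usual smooth action, and $gu$ is given by \eqref{e:action}. On $n(\Zp)$-invariant classes, $U_p=\sum_bn(b)d(p)*$.

Let $f$ be a normalised cuspidal eigenform of weight $k+2\ge2$ and level $Np^r$ with $r\ge1$, and let $j\in\ZZ$. Trivialising $\Zp(1)$ over $Y_\infty$ by the Weil pairing $\langle e_1,e_2\rangle$, we obtain Galois-equivariant maps
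\[ h_f(u):x\mapsto x(u)\langle e_1,e_2\rangle^{-j} \]
from $M(f)(j)$ to completed cohomology. If these land in the localisation at $\mathfrak m$, we call $(f,j)$ a \emph{classical point} of $R$. Then $\rho$ specialises to $M(f)(j)$, and we regard $h_f(u)$ as an element of $(\varprojlim\Pi[p^n])[1/p]$. We define $h_f^{[p]}(u)$ in the same way, using the $p$-depleted class
\[ x^{[p]}=x-p^{-1}a_p(f)\,d(p)^{-1}*x, \]
which is killed by $U_p$.

\begin{lemma}\label{l:dense}
\begin{enumerate}[(i)]
\item The points $(f,j)$ with $f$ a $p$-stabilisation of an eigenform of level $N$ are Zariski-dense in $\Spec R$.
\item Each of them is a limit of such points having a fixed slope $s>0$ and weights tending to infinity.
\item There is a homomorphism $R\to R[[\Gamma_1]]$ carrying $\rho$ to its twist by the universal character.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\HH$ is injective, Mahler's theorem shows that the $\GL_2(\Zp)$-algebraic vectors are dense in completed cohomology \cite[Proposition 5.4.1]{Eme}. They are spanned by the twists of the $x(u)$ with $x$ of level $N$. An element of $\mathbf T$ vanishing at the points in (i) is nilpotent on these vectors, with exponent bounded in terms of $N$. It is therefore nilpotent, proving (i).

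At least one $p$-stabilisation of a given form has positive slope. Moving it along the eigencurve \cite{Buz}, and using Coleman's classicality theorem, gives (ii).

The twist of a classical point by a finite-order character of $\Gamma_1$ is classical. Evaluation at all these twists embeds the compact ring $R[[\Gamma_1]]$ in a product of fields, and (iii) follows.
\end{proof}

By the same density argument, a twisted Coleman family through a classical point defines a homomorphism from $R$ to its ring of functions.

\subsection{The $q$-expansion principle}\label{s:qexp}

The Tate curve $\mathbf G_m/q^\ZZ$, with the point $\zeta_N$ and the basis $e_1=(q^{1/p^r})_r$, $e_2=\varepsilon$, gives a point of $Y_\infty$. We normalise the Weil pairing so that $\langle e_1,e_2\rangle=\varepsilon$ there. For $K/\Qp$ finite and sufficiently large, the Tate point extends to a map from $\Spec\cO_K[[q^{1/p^r}]][1/p]$ to the compactification of $Y_r$.

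This ring is a principal ideal domain, with unit group $K^\times\times(1+q^{1/p^r}\cO_K[[q^{1/p^r}]])$. The second factor is the group $\mathbb W(\cO_K)$ of big Witt vectors, with ghost components given by the logarithmic derivative. Kummer theory thus attaches to a geometric class $x$ with $\ZZ/p^n$-coefficients an element $\mathbf u(x)\in\mathbb W(\cO_K)/p^n$, for $K$ large. Passing from $r$ to $r+1$ applies the Verschiebung $V_p$. Taking $p$-typical parts, we obtain
\[ \Wh:\HH\to\mathcal Q:=\varinjlim_{V_p}W(\cO_{\Cp})\otimes_{\Zp}E/\cO. \]

Let $\theta_\infty:\tA^+\to W(\cO_{\Cp})$ be the map with ghost components $(\theta\varphi^i)_{i\ge0}$. Its kernel is $(X)$, and its cokernel is killed by $\tA^{++}$ \cite[Lemma 3.23]{BMS}. Send $a/\varphi^r(X)$ to $\theta_\infty(\varphi^{-r}a)$ in the $r$-th term of the limit. These maps are compatible with $V_p$, because $\theta(\xi)=0$ and $\theta\varphi^i(\xi)=p$ for $i\ge1$. They define a map
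\[ (\tA/\tA^+)\otimes E/\cO\to\mathcal Q \]
whose kernel and cokernel are killed by $\tA^{++}$. The source has no non-zero element killed by $\tA^{++}$, so the map is injective.

On the Tate curve, $n(b)$ multiplies $q^{1/p^r}$ by $\zeta_{p^r}^b$, and $d(p)$ replaces $q$ by $q^{1/p}$. These operations correspond to $[\varepsilon^b]$ and $\varphi$. Since $\HH=(n(1)-1)\HH$, the map $\Wh$ takes values in $X\mathcal Q$, and hence in $(\tA/\tA^+)\otimes E/\cO$. An element $\sigma\in G_{\Qp}$ fixes $e_1$, and multiplies $\zeta_N$ and $e_2$ by the cyclotomic character $\chi_N(\sigma)$ of level $Np^\infty$. Hence
\[ \sigma\Wh(x)=\Wh\big(d(\chi(\sigma))\langle\chi_N(\sigma)\rangle\sigma x\big). \]
Since $\rho\otimes\langle\chi_N\rangle=\rho'(-1)$, composition with $\Wh$ is a $\mathbf T[P]$-linear map
\begin{equation}\label{e:wh}
\Wh:\Pi\to\big(\rho'^\vee(1)\otimes\tA/\tA^+\big)^{G_\infty}.
\end{equation}

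\begin{theorem}\label{t:inj}
The map \eqref{e:wh} is injective.
\end{theorem}

\begin{proof}
Suppose its kernel $\mathcal N$ on $\Pi[\mathfrak m]$ is non-zero. The centre acts on $\Pi[\mathfrak m]$ by scalars, so $\mathcal N$ is stable under the upper triangular group $B$. Let $I_1$ be the pro-$p$ Iwahori subgroup, and $w=\stbt01p0$.

\emph{Step 1: there is a non-zero $h\in\mathcal N^{I_1}$ with $wh\in\mathcal N$.} We adapt an argument of Pa\v sk\=unas \cite{Pas}. After applying a power of $d(p)$, any vector is fixed by the lower unipotent part of $I_1$. By the Iwahori decomposition, its $I_1$-span is then its $(I_1\cap B)$-span. Hence $\mathcal N^{I_1}\ne0$. Enlarging $E$, choose in this finite-dimensional space an eigenvector $h$ for the diagonal matrices in $\GL_2(\Zp)$, satisfying $\sum_bn(b)d(p)h=\alpha h$. Apply $\stbt0110=p^{-1}d(p)w$ to this equation. For $b\ne0$ we have
\[ \stbt0110n(b)d(p)=\stbt{-p/b}10b\stbt10{p/b}1\in BI_1, \]
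while the term $b=0$ gives $wh$. So $(1-\alpha'\varphi)\Wh(wh)=0$ for some $\alpha'\in\FF$. Comparing valuations shows that $1-\alpha'\varphi$ is injective on $\FF\otimes\Cp^\flat/\cO_{\Cp^\flat}$. Thus $wh\in\mathcal N$.

\emph{Step 2: $\mathbf u(x)=0$ for $x$ in the image of $h$ or $wh$.} These classes have level $I_1$, where the parameter at the cusp is $q$. For $\ell\ne p$, listing the $\ell$-isogenies of the Tate curve gives
\[ \mathbf u(T_\ell x)=F_\ell\,\mathbf u(d(\ell)^{-1}x)+V_\ell\,\mathbf u(\langle\ell\rangle d(\ell)x), \]
where the last term is absent if $\ell\mid N$. As $x$ is an eigenvector, $F_\ell\mathbf u(x)$ is a linear combination of $\mathbf u(x)$ and $V_\ell\mathbf u(x)$. The $p$-typical part of $\mathbf u(x)$ vanishes, because $V_p$ and the inclusion $W(\cO_K)\subset W(\cO_{\Cp})$ are injective modulo $p$. By induction, the $p$-typical part of $F_n\mathbf u(x)$ vanishes for every $n$ prime to $p$. These parts determine a big Witt vector.

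\emph{Step 3.} The $d(a)$ permute the geometric components of the curve of level $I_1$ transitively, so $h$ remains injective after restriction to one component. This component has a semistable model $\mathcal X$ over $\Zp[\zeta_p]$. The special fibre consists of two Igusa curves, which are exchanged by a suitable $d(a)w$ \cite[\S13.11]{KM}.

A class $x$ in the image of $h$ defines an $\FF$-torsor on $\mathcal X_K$, for $K$ large. By Step 2, the normalisation of $\mathcal X_{\cO_K}$ in this torsor splits over the completed local ring $\cO_K[[q]]$ at one cusp of each Igusa curve. It is therefore \'etale over both generic points of the special fibre. By logarithmic purity \cite[Theorem B]{Moc} it is Kummer \'etale, so its inertia groups have order prime to $p$. Its Galois group is a $p$-group, so it is \'etale. Thus $x$ comes from the cohomology of the geometric special fibre, and is fixed by the inertia group of $\Qp(\zeta_p)$. This makes $\bar\rho(G_{\Qp})$ abelian, contrary to (H1).
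\end{proof}

\subsection{The Kirillov model}\label{s:kir}

At a classical point $(f,j)$, the representation in \eqref{e:wh} becomes $M'(f)^*(1+j)$. The vector $h_f(e_2^{[k]})$ is fixed by $n(1)$, so we may define
\[ \lambda_f=\theta\big(X\cdot\Wh h_f(e_2^{[k]})\big)\in(M'(f)^*\otimes\Cp)^{G_{\Qp}}=\DdR(M'(f)^*)/\Fil^{k+1}. \]

\begin{proposition}\label{p:classical}
For $0\le a\le k$, the element $\Wh h_f^{[p]}(e_1^ae_2^{k-a})$ is killed by $\xi^{a+1}$, and its polar part is $k!\,a!\,t^{-a-1}\lambda_f$. Moreover $\lambda_f\ne0$.
\end{proposition}

\begin{proof}
The element $\xi$ acts as $\sum_{b=0}^{p-1}n(b/p)$. For the smooth action this sum is $d(p)^{-1}U_p$, which kills $x^{[p]}$ and its translates by $n(p^{-1}\Zp)$. On $\TSym^k$, the operators $n(b/p)-1$ lower the degree in $e_1$. This proves the first claim.

For $\gamma\in\Zp^\times$, the element $d(\gamma)$ multiplies our vector by $\gamma^{j-a}$. So $t^{a+1}$ times the polar part lies in
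\[ (M'(f)^*\otimes\BdR^+/t^{a+1})^{G_{\Qp}}=\Fil^0/\Fil^{a+1}=\Fil^0/\Fil^1. \]
It is therefore determined by its leading term. Since $t=\log n(1)$ acts as $e_2\,\partial/\partial e_1$, we are reduced to $a=0$. That case is the definition of $\lambda_f$, because depletion changes $\Wh h_f(e_2^{[k]})$ by an element with denominator $\varphi^{-1}(X)$, which has no pole along $\xi=0$. The case $a=0$ and Theorem \ref{t:inj} show that $\lambda_f\ne0$.
\end{proof}

We let $\omega_f$ be the basis of $\Fil^0\DdR(M'(f))$ dual to $\lambda_f$.

\begin{remark}\label{r:faltings}
This is the usual differential of $f$, up to a sign and the Gauss sum arising from the twist. Indeed, Faltings' projection of $M(f)$ to cusp forms \cite{Fal} is induced by the Hodge--Tate map on $\Sym^k\sH^\vee$, followed by the map sending the Kummer class of a unit to its logarithmic derivative. On the Tate curve the first map is evaluation at $e_2^{[k]}$. So $\lambda_f$, which is the first ghost component of $\mathbf u$, is this projection followed by the coefficient of $q$.
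\end{remark}

\begin{theorem}\label{t:kir}
Let $V=(\rho'\otimes_{\mathbf T}R)^\vee(1)$. There is a unique $\mathbf T[P]$-linear map $\kappa:\cK(V)\to\Pi$ such that $\Wh\circ\kappa$ is the natural map.
\end{theorem}

\begin{proof}
By Theorem \ref{t:inj}, it suffices to show that the image of $\cK(V)$ is contained in $\Wh(\Pi)$. Let $x=(f,j)$ be a point as in Lemma \ref{l:dense}(ii), with $0<s<k+1$. Then $V_x=M'(f)^*(1+j)$ is absolutely irreducible at $p$. By density, $V$ is the sum of the images of the natural maps $V_x\to V$. Since $\cK$ is exact, $\cK(V)$ is the sum of the images of the $\cK(V_x)$.

The elements of $\cK(V_x)$ which map into $\Wh(\Pi)$ form an $\cO[P]$-submodule. It is open, since a lattice maps to zero. By Proposition \ref{p:classical} and \eqref{e:polar}, it contains the non-zero $E[P]$-module generated by $\Wh h_f^{[p]}(e_2^k)$. This module is dense, by \S\ref{s:rings}(c). So the submodule is all of $\cK(V_x)$.
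\end{proof}

\section{Rankin--Eisenstein classes in universal families}

\subsection{Siegel units and the diagonal mirabolic subgroup}

We restore the indices $i=1,2$, and put $T'=\rho_1'\htimes\rho_2'$ over $R$. Fixing bases of the $\bigwedge^2\rho_i$ identifies $T'$ with $T$.

Fix $c>1$ prime to $6Np$. Let $m$ run over the squarefree products of primes $\ell\equiv1\bmod p$ not dividing $cN$. Let $\QQ(m)$ be the maximal $p$-extension of $\QQ$ in $\QQ(\mu_m)$, with Galois group $\Delta_m$. Put
\[ C_m=H^0(\Spec(\QQ(m)\otimes\overline\QQ),\cO),\quad R_m=R[\Delta_m],\quad T_m=T\otimes C_m^*,\quad T'_m=T'\otimes C_m^*. \]
By Shapiro's lemma, the cohomology of $T_m$ is that of $T$ over $\QQ(m)$. By (H2), the module $H^1(\Qp,T'_m)$ is free of rank 4 over $R_m$, and its formation commutes with base change. We have $D_{C_m}=\cO\otimes\cO_{\QQ(m)}$, with $\varphi=\sigma_p$. This is free over $\cO[\Delta_m]$ on the trace $\nu_m$ of $\prod_{\ell\mid m}(-\zeta_\ell)$, and the $\nu_m$ are trace-compatible.

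Let $Y'_\infty$ classify points $(A,Q_1,Q_2)$ of $Y(m,mN)$ together with a basis $e_1,e_2$ of $T_pA$. Define
\[ \iota:Y'_\infty\to Y_{1,\infty}\times Y_{2,\infty}\times\Spec\QQ(m) \]
using the elliptic curves $A/\langle Q_1\rangle$ and $A/\langle Q_1+NQ_2\rangle$, with the images of $(mN/N_i)Q_2$ and of $e_1,e_2$, and the root of unity $\langle Q_1,NQ_2\rangle$. This is the map $(t_m\times t_m)\circ u_1\circ\Delta$ of \cite[\S3.2]{LZ}, at infinite level. It is equivariant for the diagonal action of $P_0$.

The quotient $Y'_\infty/P_0$ is the tower $Y(m,mNp^r)$. Its point $s_r$ of order $mNp^r$ is determined by $p^rs_r=Q_2$ and $mNs_r=e_2\bmod p^r$. The Siegel units ${}_c\theta_A(s_r)$, for $r\ge1$, are norm-compatible \cite[\S\S1--2]{Kato04}. Let $\mathbf g$ be the system of their Kummer classes. Pushing forward along $\iota$ gives a norm-compatible system in $H^3(S_r,\Zp(2))$, where
\[ S_r=\big((Y_{1,r}\times Y_{2,r})/P_0\big)\times\Spec\QQ(m), \]
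and all these classes extend to the models over $\ZZ[1/mNp]$. The surfaces $S_r$ are smooth and affine, so their geometric $H^3$ vanishes. We apply Hochschild--Serre and Poincar\'e duality, and localise in both factors. After localisation the geometric cohomology of $Y_{1,r}\times Y_{2,r}$ is concentrated in degree 2. We thus obtain classes, compatible in $n$,
\[ \RI_m\in H^1\Big(\ZZ[1/mNp],\ \Hom\big((\HH_1[p^n]\otimes\HH_2[p^n]\otimes C_m)^{P_0},\cO/p^n\big)\Big). \]

\begin{proposition}\label{p:U}
We have $\RI_m\circ U=\RI_m$, where $U=\sum_bn(b)d(p)\otimes\sigma_p$.
\end{proposition}

\begin{proof}
Let $P_1=d(p)P_0d(p)^{-1}$. The operator $U$ is $d(p)\otimes\sigma_p$ followed by corestriction from $P_1$ to $P_0$. Corestriction is dual to pullback. Pullback commutes with $\iota_*$, since the square formed by the quotients by $P_1$ and $P_0$ is cartesian at each level $r\ge1$.

The automorphism $\tau$ of the tower which induces $d(p)$ replaces $A$ by $A'=A/\langle e_1\bmod p\rangle$. It raises the Weil pairing on $m$-torsion to the $p$-th power, so $\iota\tau=(\tau,\tau,\sigma_p)\iota$. We are therefore reduced to showing that $\tau^*\mathbf g$ is the pullback of $\mathbf g$ to $Y'_\infty/P_1$.

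Now $\tau^*\mathbf g$ is given by the units ${}_c\theta_{A'}(s'_{r+1})$, where $s'_{r+1}$ is the image of $s_{r+1}$. The conjugates of $s'_{r+1}$ over the $r$-th level of $Y'_\infty/P_1$ are the $p$ preimages of $s_r$ under the dual isogeny $A'\to A$. Since ${}_c\theta$ is compatible with norms under isogenies \cite[Proposition 1.3]{Kato04}, the norm of this unit is ${}_c\theta_A(s_r)$, as required.
\end{proof}

\subsection{Construction and interpolation}

A \emph{geometric point} of $R$ is a pair of classical points $x=(f,j_1;g,j_2)$, of weights $k+2$ and $k'+2$, such that $j=j_1+j_2$ satisfies $0\le j\le\min(k,k')$. At such a point $T$ specialises to $M(f\otimes g)^*(-j)$. We write $\cBF^{[f,g,j]}_m$ for the corestriction to $\QQ(m)$ of the class $\cBF^{[f,g,j]}_{m,1}$ of \cite[Definition 3.5.2]{LZ}.

The space $\Fil^0\DdR(T'_{m,x}[1/p])$ is free of rank one over $E[\Delta_m]$. Let $\omega_{m,x}$ be the basis dual to $t^{-1-j}\lambda_f\otimes\lambda_g\otimes\nu_m$. For $m=1$ this is the twist of $\omega_f\otimes\omega_g$.

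\begin{theorem}\label{t:main}
There is a class $z_m\in H^1(\ZZ[1/mNp],T_m)\otimes_{R_m}H^1(\Qp,T'_m)$ such that, at every geometric point $x$,
\[ (1\otimes\exp^*)(z_{m,x})=\frac{(-1)^{j_1}}{m^j}\,\frac{(k-j)!\,(k'-j)!}{k!\,k'!}\left(1-\frac{a_p(f)a_p(g)}{p^{1+j}\sigma_p}\right)\cBF^{[f,g,j]}_m\otimes\omega_{m,x}. \]
\end{theorem}

\begin{proof}
\emph{Construction.} For a discrete module $\mathcal A$ over $(\mathbf T_1\htimes\mathbf T_2)[\Delta_m]$, put
\[ \Phi(\mathcal A)=H^1\Big(\ZZ[1/mNp],\big((\rho_1\htimes\rho_2\otimes C_m)\otimes\mathcal A\big)^\vee\Big), \]
the last tensor product being over this ring. Since $H^0(\QQ,\bar T)=0$, the functor $\Phi$ takes cokernels to kernels. The class $\RI_m$ lies in $\Phi(\mathcal A)$ for
\[ \mathcal A=\big(\Pi_1[p^n]\otimes\Pi_2[p^n]\otimes\cO[\Delta_m]\big)^{P_0}. \]
By Proposition \ref{p:U}, it lies in $\Phi(\mathcal A/(U-1))$.

Let $V_i$ and $\kappa_i$ be as in Theorem \ref{t:kir}. By Lemma \ref{l:dense}, $R_i$ is an inverse limit of finite flat $\cO$-algebras, so $V_i[p^n]$ is a union of finite free $\cO/p^n$-modules stable under $R_i[G_{\Qp}]$. We have
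\[ V_1[p^n]\otimes V_2[p^n]\otimes C_m(-1)=(T'_m/p^n)^\vee(1). \]
By (H2), Proposition \ref{p:J} applies to these finite submodules. Composing $J$ with $\kappa_1\otimes\kappa_2$, and using the basis $\nu_m$, gives a Hecke-linear and $\Delta_m$-linear map
\[ H^1(\Qp,(T'_m/p^n)^\vee(1))\to\mathcal A/(U-1). \]
We pull back $\RI_m$ along this map. By local duality, the result is an element of
\[ H^1(\ZZ[1/mNp],T_m/p^n)\otimes_{R_m}H^1(\Qp,T'_m). \]
These elements are compatible in $n$, and $z_m$ is their limit. We fix the sign of the local duality pairing so that $\exp^*$ is the transpose of $\exp$. The left-hand side of the theorem is then obtained by pairing $z_m$ with
\begin{equation}\label{e:expclass}
\exp(t^{-1-j}\lambda_f\otimes\lambda_g\otimes\nu_m).
\end{equation}

\emph{The classical vector.} Put
\[ u_j=\big(e_2^{[k-j]}\otimes e_2^{[k'-j]}\big)\,\frac{(e_2\otimes e_1-e_1\otimes e_2)^j}{j!},\qquad v=(h_f\otimes h_g)(u_j). \]
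The vector $v$ is fixed by $P_0$. We claim that $\RI_m(v)=m^{-j}\cBF^{[f,g,j]}_m$. By the projection formula, $\RI_m(v)$ modulo $p^r$ is the pushforward from $Y(m,mNp^r)$ of the cup product of $\mathbf g$ with $u_j\cdot(m\langle e_1,e_2\rangle)^{-j}$. The factor $m$ appears because the isogenies defining $\iota$ have degree $m$. Now $\mathbf g$ is the Eisenstein--Iwasawa class, whose moments are computed by cup product with powers of $e_2$ \cite[\S4.5]{KLZ}. Also $(e_2\otimes e_1-e_1\otimes e_2)\langle e_1,e_2\rangle^{-1}$ is the Clebsch--Gordan section of \cite[\S3.3]{LZ}. So the claim is \cite[Proposition 3.5.4]{LZ}.

Define $v^{[p]}$ in the same way from $h_f^{[p]}$ and $h_g^{[p]}$. For $x_1\in M(f)$ and $x_2\in M(g)$, expanding the depletions gives
\[ \sum_bn(b)d(p)*(x_1^{[p]}\otimes x_2^{[p]})=\sum_bn(b)d(p)*(x_1\otimes x_2)-p^{-1}a_p(f)a_p(g)\,x_1\otimes x_2. \]
We have $n(b)d(p)u_j=p^{-j}u_j$, and the transpose of $\sigma_p$ is $\sigma_p^{-1}$. So Proposition \ref{p:U} yields
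\begin{equation}\label{e:depl}
\RI_m(v^{[p]})=\left(1-\frac{a_p(f)a_p(g)}{p^{1+j}\sigma_p}\right)m^{-j}\cBF^{[f,g,j]}_m.
\end{equation}

\emph{The local class.} We compute with $E$-coefficients. After clearing a fixed denominator, each identity below can be reduced modulo $p^n$. Using \eqref{e:polar} and \S\ref{s:rings}(a), choose $y_1,y_2\in\xi^{-j-1}\tD^{++}$ with polar parts $t^{-j-1}\lambda_f$ and $t^{-j-1}\lambda_g$. Their classes in $\cK$ are killed by $X^{j+1}$, so $t$ acts on them. Proposition \ref{p:classical} gives
\[ \kappa_1(t^{j-a}y_1)=\frac{h_f^{[p]}(e_1^ae_2^{k-a})}{k!\,a!}\qquad(0\le a\le j), \]
and similarly for $y_2$.

Choose $F\in E[X]$ with $F\equiv t^{j+1}\bmod X^{2j+2}$, and put $y=Fy_1\otimes y_2\otimes\nu_m$. Then $\mu(y)$ lies in $\xi^{-j-1}\tD^{++}$, with polar part $t^{-1-j}\lambda_f\otimes\lambda_g\otimes\nu_m$. By Lemma \ref{l:exp}, $\partial\mu(y)$ is the class \eqref{e:expclass}.

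Since $dX/(1+X)=dt$, we may compute $\Theta(y)$ with the dual bases $(t^a)$ and $(t^{-a-1})$ of $E((X))$. We find
\[ \Theta(y)=\sum_{a=0}^jt^{j-a}y_1\otimes d(-1)(t^ay_2)\otimes\nu_m, \]
which is $\Gamma$-invariant. The element $d(-1)$ multiplies $t^ay_2$ by $(-1)^{j-a+j_2}$. Comparing with the binomial expansion of $u_j$, we obtain
\[ (\kappa_1\otimes\kappa_2)\Theta(y)=(-1)^{j_1}\frac{(k-j)!\,(k'-j)!}{k!\,k'!}\,v^{[p]}\otimes\nu_m. \]
The theorem now follows from Proposition \ref{p:J} and \eqref{e:depl}.
\end{proof}

\section{The explicit reciprocity law}

\subsection{A vanishing criterion}

Let $V$ be a crystalline representation with non-negative Hodge--Tate weights and distinct Frobenius eigenvalues. We recall three properties of Perrin-Riou's regulator $\cL$, which maps $H^1_{\Iw}(\Qp,V)$ to $\Dcris(V)$-valued functions on weight space; see \cite{PR} and \cite[Appendix B]{LZ14}.
\begin{itemize}
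\item Its determinant is non-zero on each component of weight space.
\item Its coordinate along a $\varphi$-eigenvector of eigenvalue $\alpha^{-1}$ has growth order at most $v_p(\alpha)$.
\item Let $j\ge0$, and let $\eta$ have conductor $p^n>1$. At the character $j+\eta$, the map $\cL$ is a non-zero multiple of $\varphi^n\exp^*$. In particular, it takes values in $\varphi^n\Fil^{-j}\Dcris(V)$.
\end{itemize}
Fix a component $\cW_0$ of weight space. By the \emph{$j$-th layer} we mean the set of characters $j+\eta$ in $\cW_0$ with $\eta\ne1$ of finite order. If a function of growth order at most $h$ vanishes to order $m_j$ on the $j$-th layer, and $\sum m_j>h$, then it is zero. The next proof refines the use of this principle in \cite[Proposition 3.5.11 and Theorem 7.1.2]{LZ}.

\begin{proposition}\label{p:isotropy}
Let $q\in H^1(\Qp,T'_m)^{\otimes2}$ be a symmetric tensor. If $(\exp^*\otimes\exp^*)(q_x)=0$ at every geometric point $x$, then $q=0$.
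\end{proposition}

\begin{proof}
We may treat each character of $\Delta_m$ separately. Such a character only multiplies the Frobenius eigenvalues by a root of unity, and we omit it from the notation.

By Lemma \ref{l:dense}, it suffices to show that $q$ vanishes at twists of pairs $f,g$ of levels $N_1,N_2$ of the following kind. Put $a=k+1$ and $b=k'+1$. The Hecke polynomials at $p$ have roots $\alpha_f,\alpha_g$ of valuations $s,s'>0$, and
\[ b>2s+2s',\qquad a>2b. \]
Let $V=M'(f)\otimes M'(g)$. The twists of our point fill out a component $\cW_0$. Over it, $S=(\cL\otimes\cL)(q)$ is a symmetric $4\times4$ matrix of functions, and we must show that $S=0$. Let $x_1,\dots,x_4$ be the coordinates on $\Dcris(V)$ belonging to $\alpha_f\alpha_g$, $\alpha_f\beta_g$, $\beta_f\alpha_g$, $\beta_f\beta_g$, in this order. We view $S$ as a bilinear form on their span.

\emph{The diagonal entries vanish.} Each $x_i$ corresponds to a pair of $p$-stabilisations. Choose small connected affinoid neighbourhoods of these in the normalised eigencurves. Over each, the $(\varphi,\Gamma)$-module of the dual Galois representation has a map to the unramified rank one module with Frobenius $a_p^{-1}$, which is non-zero at the given point \cite[\S6.3]{KPX}. The construction of \cite[\S6.2]{LZ} therefore extends $S_{ii}$, up to a non-zero scalar, to a function on the product of these neighbourhoods with $\cW_0$. By hypothesis, this function vanishes on the $j$-th layer at all classical points whose weights are both at least $j+2$. Here we absorb $\eta$ into the first form. These points are Zariski-dense, so $S_{ii}=0$.

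\emph{The other entries vanish.} Their growth orders are bounded as follows:
\[ \begin{array}{c|c|c|c|c}
S_{12}&S_{13}&S_{24}&S_{14},\ S_{23}&S_{34}\\\hline
b+2s&a+2s'&a+2b-2s'&a+b&2a+b-2s
\end{array} \]
Suppose the linear forms $u,u'$ annihilate $\varphi^n\Fil^{-j}$. Then at $j+\eta$ the function $S(u,-)$ vanishes, and $S(u,u')$ vanishes to order 2. Since $f$ and $g$ are non-ordinary, weak admissibility shows that $\varphi^n\omega_f$ and $\varphi^n\omega_g$ have both eigen-coordinates non-zero. There are three ranges of $j$.
\begin{enumerate}[(I)]
\item For $0\le j<b$, the space $\varphi^n\Fil^{-j}$ is spanned by a vector $(l_1,\dots,l_4)$ with all $l_i\ne0$. Taking $u=u'=x_i/l_i-x_{i'}/l_{i'}$, we see that every entry of $S$ vanishes to order 2.
\item For $b\le j<a$, it is $\varphi^n\omega_f\otimes\Dcris(M'(g))$. Its annihilator is spanned by $u=x_1-lx_3$ and $u'=x_2-lx_4$, for some $l\ne0$.
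\item For $a\le j<a+b$, it is the kernel of a linear form $u''$ with all four coefficients non-zero.
\end{enumerate}
Range I gives $S_{12}$ a total multiplicity $2b>b+2s$, so $S_{12}=0$. In range II, the functions $S(u,u)$ and $S(u',u')$ show that $S_{13}$ and $S_{24}$ vanish to order 2. Their total multiplicity is at least $2a$, so both are zero.

Next, $S_{14}$ and $S_{23}$ vanish in range II, by considering $S(u',x_1)$ and $S(u,x_2)$. They vanish in range III, by considering $S(u'',x_1)$ and $S(u'',x_2)$. Their total multiplicity is at least $a+2b$, so both are zero.

Finally, $S(u,u')$ shows that $S_{34}$ vanishes to order 2 in range II, and $S(u'',x_3)$ shows that it vanishes in range III. The total is at least $2a+b>2a+b-2s$, so $S_{34}=0$.
\end{proof}

\subsection{Skew-symmetry and norm relations}

Let $P_\ell(Z)=\det(1-Z\operatorname{Frob}_\ell\mid T)$, with $\operatorname{Frob}_\ell$ the arithmetic Frobenius. Put
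\[ \mathcal P_\ell=\sigma_\ell\Big((\ell-1)\big(1-\langle\ell\rangle_1\langle\ell\rangle_2\sigma_\ell^{-2}\big)-\ell P_\ell(\ell^{-1}\sigma_\ell^{-1})\Big). \]

\begin{theorem}\label{t:skew}
\begin{enumerate}[(i)]
\item The class $z_m$ is uniquely determined by Theorem \ref{t:main}.
\item The tensor $\loc_p(z_m)\in H^1(\Qp,T_m)^{\otimes2}$ is alternating.
\item The image of $z_{m\ell}$ under $R_{m\ell}\to R_m$ is $\mathcal P_\ell\,z_m$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Since $H^0(\QQ,\bar T)=0$, the cohomology of $T_m$ over $\ZZ[1/mNp]$ is computed by a complex $K^1\to K^2$ of finite free modules, compatibly with base change. Write the difference of two solutions in a basis of $K^1$. Each coordinate $y\in H^1(\Qp,T'_m)$ satisfies $\exp^*(y_x)=0$ at every geometric point. Proposition \ref{p:isotropy} gives $y\otimes y=0$, and so $y=0$ since $R_m$ is reduced.

(ii) The classes $\cBF_m^{[f,g,j]}$ lie in $H^1_{\mathrm g}$ at $p$ \cite[\S3.3]{KLZ}, so they are killed by $\exp^*$. By Theorem \ref{t:main}, Proposition \ref{p:isotropy} applies to the symmetrisation of $\loc_p(z_m)$.

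(iii) At each geometric point, the classes $m^{-j}\cBF^{[f,g,j]}_m$ satisfy this relation, by \cite[Theorem 3.4.1]{LLZ} and \cite[\S5.6]{KLZ}. The bases $\omega_{m,x}$ are compatible in $m$, so the argument for (i) applies.
\end{proof}

This completes the proof of Theorem A, with $z=z_1$. For a fixed pair of forms, some of the skew-symmetry relations in (ii) were obtained in \cite{BLLV}.

\subsection{Coleman families and critical values}

Let $f,g$ be newforms of levels $N_1,N_2$, with noble $p$-stabilisations $f_\alpha,g_\alpha$ in the sense of \cite[Definition 4.6.3]{LZ}. Suppose $x=(f_\alpha,j_1;g_\alpha,j_2)$ is a point of $R$, and put $j=j_1+j_2$. Let $\cF,\cG$ be the Coleman families through $f_\alpha,g_\alpha$, over small discs $B_1,B_2$. Let $\cW_0$ be the component of weight space containing $j$.

Varying $j_1$ together with the two forms gives a map $R\to\cO(B_1\times B_2\times\cW_0)$. Let $\cL^{--}$ be the Perrin-Riou logarithm of the quotient $\mathscr F^{--}$ of the $(\varphi,\Gamma)$-module of $T'$ \cite[\S\S6.2, 7.1]{LZ}. We make it scalar-valued using the basis $\omega_\cF\otimes\omega_\cG$ of \cite[Theorem 6.4.1]{LZ}. We write $\doteq$ for equality up to a constant $p$-adic unit, arising from signs, powers of 2 and Gauss sums of conductor dividing $N$.

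\begin{theorem}\label{t:recip}
\begin{enumerate}[(i)]
\item Over $B_1\times B_2\times\cW_0$ we have $(1\otimes\cL^{--})(z)\doteq\cBF^{[\cF,\cG]}_{1,1}$.
\item Suppose $k>k'$, that $\frac{k+k'+1}2\le j\le k$ and $2j\ne k+k'+2$, and that $\varepsilon_f\varepsilon_g$ does not have $p$-power order. Then
\[ (\exp^*\otimes\exp^*)(\loc_pz_x)\doteq\left(c^2-\frac{c^{2j-k-k'}}{\varepsilon_f(c)\varepsilon_g(c)}\right)\frac{L^{(p)}(f,g,1+j)}{\pi^{2j+1-k'}\langle f,f\rangle}\ \omega_f^*\otimes\omega_f\otimes\mathrm{id}_g. \]
Here $L^{(p)}$ omits the Euler factor at $p$, the vector $\omega_f^*\in\Fil^0\DdR(M(f)^*)$ is the differential of the conjugate form, and $\mathrm{id}_g$ is the identity tensor in $\DdR(M(g)^*)\otimes\DdR(M(g))$, with its second factor twisted to $M'(g)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $e(\alpha)=(1-p^j/\alpha)(1-\alpha/p^{1+j})^{-1}$. At an integer $j\ge0$ for which $e(\alpha_f\alpha_g)$ is finite, $\cL^{--}$ specialises to $j!\,e(\alpha_f\alpha_g)\exp^*$. By Theorem \ref{t:main} and Remark \ref{r:faltings}, the left-hand side of (i) therefore specialises at geometric integer points, up to a constant, to
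\[ \left(1-\frac{p^j}{\alpha_f\alpha_g}\right)\frac{\cBF_1^{[f_\alpha,g_\alpha,j]}}{(-1)^jj!\binom kj\binom{k'}j}. \]
This is the interpolating property of $\cBF^{[\cF,\cG]}_{1,1}$ \cite[Theorem 5.4.2]{LZ}. Such points are dense, and $H^1$ embeds in a free module compatibly with base change. This proves (i).

In (ii), skew-symmetry shows that the left-hand side is $A\cdot\omega_f^*\otimes\omega_f\otimes\mathrm{id}_g$ for some scalar $A$. The factors $e(\alpha_f\alpha_g)$ and $e(\alpha_f\beta_g)$ are finite and non-zero, for weight reasons. By (i), the specialisation of $\cBF^{[\cF,\cG]}_{1,1}$ has dual exponential $j!\,e(\alpha_f\alpha_g)A\cdot\omega_f^*\otimes\eta$, where $\eta$ is the $\beta_g^{-1}$-eigenvector which pairs to 1 with $\omega_g$. Write $c_x$ for the factor involving $c$. By \cite[Corollary 6.4.3 and Theorem 7.1.4]{LZ}, the function $L_p^{\mathrm{geom}}$ of \cite[\S9.1]{LZ} then satisfies
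\[ c_x\,\mathcal E(f)\mathcal E^*(f)\,L_p^{\mathrm{geom}}(x)\doteq j!\,(j-k'-1)!\,e(\alpha_f\alpha_g)\,e(\alpha_f\beta_g)\,A, \]
where $\mathcal E(f)=1-\beta_f/p\alpha_f$ and $\mathcal E^*(f)=1-\beta_f/\alpha_f$. On the other hand, \cite[Theorem 9.3.2]{LZ} states that
\[ \mathcal E(f)\mathcal E^*(f)\,L_p^{\mathrm{geom}}(x)\doteq j!\,(j-k'-1)!\prod_{\gamma\in\{\alpha_g,\beta_g\}}\left(1-\frac{p^j}{\alpha_f\gamma}\right)\left(1-\frac{\beta_f\gamma}{p^{1+j}}\right)\cdot\frac{L(f,g,1+j)}{\pi^{2j+1-k'}\langle f,f\rangle}. \]
The product, divided by $e(\alpha_f\alpha_g)e(\alpha_f\beta_g)$, is the full Euler polynomial at $p$ evaluated at $p^{-1-j}$. This gives (ii).
\end{proof}

\section{Bounding Selmer groups}

\subsection{Notation and hypotheses}\label{s:hyp}

In addition to (H1) and (H2), we now assume:
\begin{itemize}
\item (big image) $\bar T$ is absolutely irreducible. The group $\Gal(\overline\QQ/\QQ(\mu_{p^\infty}))$ contains an element acting on $\bar T$ as $-1$, and an element whose characteristic polynomial on $\bar T$ has 1 as a simple root.
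\item (no local zero) $H^2(\QQ_\ell,\bar T)=0$ for all $\ell\mid N$.
\end{itemize}
The simple root forces $\det\bar\rho_1\det\bar\rho_2\ne1$. We may therefore choose $c$ so that the factor $c_x$ above is a unit.

Let $\cR$ be the normalisation of an irreducible component of $\Spec R$. We assume that this component contains a classical point whose two forms have prime-to-$p$ conductors $N_1$ and $N_2$; their levels at $p$ are arbitrary. The ring $\cR$ is a complete local normal domain, flat over $\cO$.

\begin{lemma}\label{l:nonzero}
The class $\loc_p(z)$ is non-zero over $\cR$. The twisting map of Lemma \ref{l:dense}(iii) induces a map $\cR\to\cR[[\Gamma_1]]$.
\end{lemma}

\begin{proof}
The conductor at $\ell\ne p$ can only drop under specialisation, and takes its generic value on a dense open set. So Lemma \ref{l:dense} gives a pair of noble newforms of levels $N_1,N_2$, a twist of which lies on this component and on no other. The space $B_1\times B_2\times\cW_0$ for this pair maps to the component. It contains points as in Theorem \ref{t:recip}(ii) with $1+j$ in the range of absolute convergence, and there the $L$-value is non-zero.

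Let $\mathfrak a$ be the minimal prime of the component. The kernel of $R\to\cR[[\Gamma_1]]$ is a prime contained in $\mathfrak a$, so it equals $\mathfrak a$. Since $\cR[[\Gamma_1]]$ is normal, the map extends to $\cR$.
\end{proof}

Write $H^i(-)=H^i(\ZZ[1/Np],-)$. The complex computing the cohomology of $T_\cR=T\otimes\cR$ has the form $K^1\to K^2$, with free modules of ranks $h+2$ and $h$, by the Euler characteristic formula. Put
\[ \mathfrak D=\det{}^{-1}_\cR R\Gamma(\ZZ[1/Np],T_\cR)=\textstyle\bigwedge^{h+2}K^1\otimes\bigwedge^h(K^2)^*. \]
Contraction with the $h$ coordinates of the differential maps $\mathfrak D$ to the alternating tensors in $H^1(T_\cR)\otimes K^1$. Localising the second factor at $p$ gives a map
\begin{equation}\label{e:det}
\mathfrak D\to H^1(T_\cR)\otimes H^1(\Qp,T_\cR),
\end{equation}
compatible with base change. Over a domain, it is zero unless $H^2$ is torsion. Over a discrete valuation ring with $H^2$ of finite length, a basis of $\mathfrak D$ goes to $\delta\,(y_1\otimes\loc_py_2-y_2\otimes\loc_py_1)$. Here $y_1,y_2$ is a basis of $H^1$, and the valuation of $\delta$ is the length of $H^2$.

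\subsection{The zeta element}

\begin{theorem}\label{t:zeta}
The module $H^2(T_\cR)$ is torsion, and $z$ is the image under \eqref{e:det} of a unique element $\zeta\in\mathfrak D$.
\end{theorem}

\begin{proof}
Consider local homomorphisms $x:\cR\to\cO'$, where $\cO'$ is the ring of integers of a finite extension of $E$. Call $x$ \emph{general} if $z_x\ne0$ and $\operatorname{Frob}_\ell^{p^r}-1$ is injective on $T_x$ for all $\ell\nmid Np$ and all $r\ge0$. By Lemma \ref{l:nonzero}, this asks that countably many non-zero elements of $\cR$ do not vanish at $x$.

We note that an $\cO$-flat complete Noetherian local ring with finite residue field has an $\cO'$-point avoiding any given countable set of non-zero-divisors. Indeed, its quotient by a minimal prime is finite over a power series ring over $\cO$, and we may take norms and apply Baire's theorem. In particular, general points exist.

\emph{The Euler system bound.} Let $x$ be general, and choose a surjection $\lambda:H^1(\Qp,T_x)\to\cO'$ with $c_1=(1\otimes\lambda)(z_x)\ne0$. Put $\Lambda=\cO'[[\Gamma_1]]$. The local cohomology of $T_x\otimes\Lambda[\Delta_m]$ is free, so $\lambda$ lifts to a compatible system of $\Lambda[\Delta_m]$-valued functionals $\lambda_m$. By Theorem \ref{t:skew}, the classes $(1\otimes\lambda_m)(z_m)$ satisfy the norm relations with factors $\mathcal P_\ell$, and their localisations at $p$ lie in $\ker\lambda_m$.

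We have $\mathcal P_\ell\equiv-\sigma_\ell P_\ell(\sigma_\ell^{-1})\bmod(\ell-1)$. The modification of \cite[\S7.3]{LLZ} therefore turns these classes into an Euler system with bottom class $c_1$. It uses only restriction and group ring operators, so it preserves the condition at $p$. By \cite[Theorem 3.2.4]{MR} we obtain a Kolyvagin system with bottom class $c_1$.

As in \cite{Buy}, this system satisfies the local condition $\ker\lambda$ at $p$. To see this, note that its classes are linear combinations of derivative classes. The restriction of a derivative class to $\QQ(m)$ is killed by $\lambda_m$, and $\lambda_m\circ\operatorname{res}$ is $\lambda$ multiplied by the norm element of $\Delta_m$.

The prime-to-$p$ parts of the two elements in the big image hypothesis verify (H.2) and (H.3) of \cite[\S3.5]{MR}. Hypothesis (H.1) there is assumed, and (H.4) holds since $p\ge5$. The local conditions are saturated. So \cite[Theorem 5.2.2]{MR} applies: the length of the dual Selmer group is at most the divisibility index $\operatorname{ind}(c_1)$ of $c_1$ in $H^1(T_x)$. By the no local zero hypothesis, the local conditions at $\ell\mid N$ are the full local cohomology groups, and all local $H^2$ terms vanish. Poitou--Tate duality then turns the bound into
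\begin{equation}\label{e:bound}
\operatorname{length}H^2(T_x)+\operatorname{length}\big(\cO'/\lambda(H^1(T_x))\big)\le\operatorname{ind}(c_1).
\end{equation}

\emph{The generic fibre.} By \eqref{e:bound}, $H^2(T_\cR)$ is torsion, so $H^1(T_\cR)$ has rank 2. The tensor $\loc_p(z)$ is alternating and non-zero. It follows that $\loc_p$ is generically injective on $H^1(T_\cR)$, and that $z$ generically comes from $\bigwedge^2H^1(T_\cR)$. Hence $z$ is $u$ times the image of a basis of $\mathfrak D$, for a unique non-zero $u\in\operatorname{Frac}\cR$.

\emph{Integrality.} Let $x$ be a general point at which a fixed denominator of $u$ does not vanish, and let $v$ be the normalised valuation of $\cO'$. Choose a basis $y_1,y_2$ of $H^1(T_x)$ with $\lambda(y_2)=0$. Then $c_1=-u(x)\,\delta\,\lambda(y_1)\,y_2$, so \eqref{e:bound} reads
\[ v(\delta)+v(\lambda(y_1))\le v(u(x))+v(\delta)+v(\lambda(y_1)). \]
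Thus $u(x)$ is integral.

Suppose $u\notin\cR$. Then $u$ is not integral over $\cR$, so $u^{-1}$ is not a unit in $\cR[u^{-1}]$. Hence $u^{-1}$ and the maximal ideal of $\cR$ generate a maximal ideal of this ring. Apply the remark at the start of the proof to the completion at this ideal. We obtain a point $x$ as above with $v(u(x))<0$, which is a contradiction. So $u\in\cR$.
\end{proof}

\subsection{Corollaries}

Let $x$ be any $\cO'$-point of $\cR$, and $\Lambda=\cO'[[\Gamma_1]]$. Write $H^i_{\Iw}(T_x)=H^i(T_x\otimes\Lambda)$. Let $z_{x,\Iw}$ and $\zeta_{x,\Iw}$ be the specialisations of $z$ and $\zeta$ along the twisting map $\cR\to\Lambda$.

\begin{corollary}\label{c:imc}
Suppose $z_{x,\Iw}\ne0$. Then $H^2_{\Iw}(T_x)$ is a torsion $\Lambda$-module, and
\[ \operatorname{char}_\Lambda H^2_{\Iw}(T_x)\quad\text{divides}\quad\operatorname{char}_\Lambda\Big(\big(\textstyle\bigwedge^2H^1_{\Iw}(T_x)\big)^{**}\big/\Lambda\,\zeta_{x,\Iw}\Big). \]
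If the two ideals are equal for one such point $x$, then they are equal for all of them.
\end{corollary}

\begin{proof}
The map \eqref{e:det} is non-zero over $\Lambda$, so $H^2_{\Iw}(T_x)$ is torsion. Localising at height one primes shows that the ratio of the two ideals is generated by the image of $u$ in $\Lambda$. The map $\cR\to\Lambda$ is local, so this image is a unit if and only if $u\in\cR^\times$. That condition does not depend on $x$.
\end{proof}

Equality of these ideals is Kato's form of the main conjecture for $T_x$, with $\zeta$ as zeta element. Thus, on a given component, the main conjecture for forms of arbitrary weights, slopes and levels at $p$ reduces to the main conjecture for any one pair with non-zero cyclotomic class.

\end{document}
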